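\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Str}{\mathcal{O}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\VV}{\mathbf{V}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\quo}{/\!/}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{defi}[Thm]{Definition}
\numberwithin{equation}{section}
\title{Isomorphisms of chiral quantizations via hyperk\"ahler cones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We show that the smooth locus of a terminal hyperk\"ahler cone $X$ has at most one
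graded chiralization. As a consequence, simple vertex operator algebras with associated
variety $X$ and generically reduced associated scheme all have the same canonical finite
conformal extension $\VV(X)$. In particular, $X$ determines their central charge and
their levels. Under a condition on ordinary modules such an algebra equals $\VV(X)$, and
so do BRST reductions of free fields under a condition on the moment map. For these
algebras an isomorphism of Higgs branches lifts to an isomorphism of vertex algebras.
The main tool is a vanishing theorem for the first cohomology of tensor bundles on the
smooth locus of $X$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper studies to what extent a vertex operator algebra is determined by its
associated variety. Let us first fix the terminology.

We work over $\C$. By a \emph{vertex operator algebra} (VOA) we mean a purely even conformal
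vertex algebra $V=\bigoplus_{\Delta\in\frac12\Z_{\geqslant0}}V_\Delta$ with $V_0=\C$, whose
Poisson algebra $R_V=V/V_{(-2)}V$ is finitely generated. We put the image of $V_\Delta$ in
$R_V$ in weight $2\Delta$, so that the bracket has weight $-2$. Let $X$ be a conical
symplectic singularity. We say that $V$ is a \emph{chiral quantization} of $X$ if $R_V$ is
generically reduced and an isomorphism of graded Poisson algebras $(R_V)_{red}\cong\C[X]$ is
given. The basic example is the $\beta\gamma$-system of a symplectic vector space.
We do not require $V$ to be a flat deformation of the algebra of functions on the arc space of $X$.

For associative algebras the corresponding question is settled. In \cite{L1} Losev proved that
certain W-algebras, quantum Hamiltonian reductions and spherical symplectic reflection algebras
are isomorphic. He realized them as algebras of sections of sheaves on a symplectic resolution
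and used the uniqueness theorem of Bezrukavnikov and Kaledin \cite{BK} for such sheaves. Later
he classified the filtered quantizations of all conical symplectic singularities \cite{L2}.

The question for vertex algebras comes from four-dimensional $\mathcal N=2$ superconformal
field theory. Such a theory has a chiral algebra \cite{B+}, whose associated variety is expected
to be the Higgs branch \cite{BR}. Beem, Meneghelli and Rastelli \cite{BMR} proposed that,
conversely, the chiral algebra can be recovered from the Higgs branch and the theory that remains
at its generic point. Our assumption that $R_V$ is generically reduced corresponds to the case
when nothing remains there. Sheaves of vertex algebras have been constructed on many symplectic
varieties, see \cite{AKM,Ku,AKMo,CSYZ}. Their deformation theory is understood for cotangent
bundles \cite{GMS} and for smooth affine varieties \cite{BN}. We know of no general uniqueness
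theorem for singular cones.

The method of \cite{L1} rests on the vanishing of $H^1$ of the structure sheaf. In the chiral
setting this sheaf is replaced by the sheaf of functions on arcs, which involves all tensor powers
of the cotangent bundle and does have cohomology. In fact, uniqueness is false in general: the
simple affine VOAs of $\mathfrak{sl}_2$ at levels $-1/2$ and $-4/3$ both quantize $\C^2/\pm1$.
We show that singularities of codimension $2$ are responsible for this failure.

Suppose that $X$ is terminal, so that it is smooth in codimension $2$, and that it is a
hyperk\"ahler cone in the sense of Definition \ref{def:cone}. We prove the following.

1) Any two graded sheaves of vertex algebras quantizing the arc space of the smooth locus of $X$
are uniquely isomorphic (Theorem \ref{Thm:unique}). So, if such a sheaf exists, its global
sections give a vertex algebra $\VV(X)$ that depends only on the graded symplectic variety $X$.

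2) Every simple chiral quantization $V$ of $X$ embeds conformally into $\VV(X)$, and $\VV(X)$ has
finite length over $V$. If $V$ is self-dual and has no simple ordinary module of full support with
lowest weight in $\{\frac32,2,\frac52,\ldots\}$, then $V=\VV(X)$ (Theorem \ref{Thm:main}).

3) If $X$ is a Hamiltonian reduction of a vector space, then the corresponding BRST reduction equals
$\VV(X)$, under a condition on jets of the zero fiber of the moment map (Theorem \ref{Thm:BRST}).

We expect that the condition on modules in 2) is superfluous, but we do not prove this. Without it,
our result determines $V$ up to a finite extension.

Hyperk\"ahler quotients of vector spaces and closures of minimal nilpotent orbits \cite{Sw} are
hyperk\"ahler cones. Odaka \cite{O}, continuing \cite{NO,XZ}, has recently constructed hyperk\"ahler
cone metrics on arbitrary symplectic singularities. We do not use his theorem, and keep the metric
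as a hypothesis. It enters only the proofs: the isomorphisms of varieties that we lift need not be
isometries.

\subsection{Content of the paper}
Section \ref{S:van} contains the geometric input, Theorem \ref{Thm:van}. It says that the first
cohomology of a tensor bundle on the smooth locus of $X$ vanishes below an explicit weight. For an
isolated singularity this is a version of the vanishing theorems for instantons on compact twistor
spaces due to Hitchin \cite{H} and to Nagatomo and Nitta \cite{NN}. We also use the Penrose
transform. The new difficulty is that the link of $X$ is singular and we have no estimates for the
metric near its singular points. We replace integration by parts by a maximum principle, in the
spirit of quaternionic pluripotential theory \cite{AV}. The required barrier function is built
from a resolution of singularities, and this is where terminality is used.

Section \ref{S:chiral} deals with sheaves of vertex algebras: we prove the uniqueness theorem, define
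$\VV(X)$, and discuss localization. The results on VOAs are stated and proved in Section \ref{S:VOA},
and those on Hamiltonian reduction in Section \ref{S:red}.

\subsection{Conventions and notation}
The $n$-th product in a vertex algebra is $a_{(n)}b$, the translation operator is $\partial$, and
$L_n$ are the Virasoro modes. A module is \emph{ordinary} if $L_0$ acts semisimply, with finite
dimensional eigenspaces and spectrum bounded below. A simple VOA is \emph{self-dual} if $L_1V_1=0$,
see \cite{Li1}. We write $\T$ and $\Omega$ for the holomorphic tangent and cotangent bundles. A subscript
$w$ denotes the part of weight $w$ for a $\C^\times$-action. Quaternions are written as $q=q_1+q_2j$
with $q_1,q_2\in\C$; this identifies $\HH$ with $\C^2$.

\section{A vanishing theorem}\label{S:van}
\subsection{Hyperk\"ahler cones}
Let $X$ be a conical symplectic singularity of dimension $2n$. Thus $X$ is normal and affine,
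$\C[X]=\bigoplus_{w\geqslant0}\C[X]_w$ with $\C[X]_0=\C$, and $X^{reg}$ carries a symplectic form
$\omega$ that extends regularly to a resolution. We always assume that $\omega$ has weight $2$.
Set $U:=X^{reg}\setminus\{0\}$. We call $X$ \emph{terminal} if $X\setminus U$ has codimension at
least $4$. In this case $n\geqslant2$.

\begin{defi}\label{def:cone}
We say that $X$ is a \emph{hyperk\"ahler cone} if $U$ has a hyperk\"ahler structure $(g,I,J,K)$, with
$I$ the given complex structure and $\omega=\omega_J+i\omega_K$, and a real vector field $\xi$ such that:
\begin{enumerate}
\item $\nabla\xi=\operatorname{id}$ for the Levi-Civita connection $\nabla$;
\item the fields $a\xi$, $a\in\HH$, generate a left action of $\HH^\times$ on $U$ that extends the given
action of $\C^\times$ (here $\HH$ acts on tangent vectors through $I,J,K$);
\item $r:=|\xi|$ extends to a continuous positive function on $X\setminus\{0\}$.
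\end{enumerate}
\end{defi}

\begin{Thm}\label{Thm:van}
Let $X$ be a terminal hyperk\"ahler cone, $F=\Omega^{\otimes a}\otimes\T^{\otimes b}$, and $m=w-a+b$.
Then $H^0(U,F)_w=0$ if $m\leqslant-1$, and $H^1(U,F)_w=0$ if $m\leqslant-2$.
\end{Thm}

Here the cohomology is that of algebraic coherent sheaves. Note that the Atiyah class of $U$ lies in
$H^1(U,\Omega^{\otimes2}\otimes\T)_0$, where $m=-1$. The proof occupies the rest of the section.

\subsection{The Penrose transform}
Since $\nabla(a\xi)=a$ is parallel, the curvature of $\nabla$ vanishes when one of its arguments is
$a\xi$. As $\HH^\times$ is simply connected, parallel transport along orbits lifts the action of
$\HH^\times$ to $F$, preserving the connection and the Hermitian metric. The equation
$\nabla(a\xi)=a$ also shows that, after parallel transport, the differential of $x\mapsto qx$ is
multiplication by $q$.

For a local section $s$ of $F$ let $s^q(x)\in F_x$ be the transport of $s(qx)$. Let $s$ be holomorphic
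of weight $w$, defined on a $\C^\times$-stable open set. The orbit map
$\C^2\setminus\{0\}\to U$, $q\mapsto qx$, is holomorphic. Hence:
\begin{itemize}
\item[(a)] for fixed $x$, the function $q\mapsto s^q(x)$ is holomorphic and homogeneous of degree $m$;
\item[(b)] for fixed $q$, the section $s^q$ is holomorphic for the complex structure $q^{-1}Iq$. That is,
$\nabla_vs^q=0$ whenever $qv$ has type $(0,1)$.
\end{itemize}
Property (a) already gives the assertion about $H^0$ in Theorem \ref{Thm:van}.

For a unit tangent vector $v$, let $\Box_v$ be the trace of the second covariant derivative over the
quaternionic line $\HH v$:
$$\Box_v=\nabla^2_{v,v}+\nabla^2_{Iv,Iv}+\nabla^2_{Jv,Jv}+\nabla^2_{Kv,Kv}.$$

\begin{Lem}\label{Lem:harm}
If $s$ is holomorphic for a complex structure $I'=q^{-1}Iq$, then $\Box_vs=0$ for all $v$.
\end{Lem}
\begin{proof}
Let $\Theta$ be the curvature of $F$. Differentiating $\nabla_{I'u}s=i\nabla_us$ we get
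$\nabla^2_{u,u}s+\nabla^2_{I'u,I'u}s=-i\Theta(u,I'u)s$. Add these equations for $u=v$ and $u=J'v$, where
$J'=q^{-1}Jq$. The right hand sides cancel, because $\Theta$ is $J'$-invariant and $I'J'=-J'I'$.
\end{proof}

Now let $m\leqslant-2$. Represent $e\in H^1(U,F)_w$ by a \v{C}ech cocycle $(s_{ij})$ of weight $w$ on a
finite cover by $\C^\times$-stable open sets $U_i$. For $x\in U$ the sets
$D_i(x)=\{q\mid qx\in U_i\}/\C^\times$ cover $\PP^1$. By (a), the functions $s_{ij}^q(x)$ form a cocycle on
this cover. Denote its class by
$$\varphi(x)\in H^1(\PP^1,\Str(m))\otimes F_x.$$
Fix a Hermitian norm on the vector space $H^1(\PP^1,\Str(m))$.

\begin{Prop}\label{Prop:Penrose}
\begin{enumerate}
\item The function $u=|\varphi|^2$ is smooth, $u(tx)=t^{2m}u(x)$ for $t>0$, and $\Box_vu\geqslant0$ for all $v$.
\item If $\varphi=0$, then $e=0$.
\end{enumerate}
\end{Prop}
\begin{proof}
Choose a partition of unity $(\chi_i)$ on $\PP^1$ subordinate to $(D_i(x_0))$. It remains subordinate to
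$(D_i(x))$ for $x$ close to $x_0$. By Serre duality, the components of $\varphi(x)$ are the integrals
$$\int_{\PP^1}\sum_{i,j}\chi_i\,s^q_{ij}(x)\,\bar\partial\chi_j\wedge\eta,\qquad
\eta\in H^0(\PP^1,\Omega(-m)).$$
So $\varphi$ is smooth, and $\Box_v\varphi=0$ by (b) and Lemma \ref{Lem:harm}. This implies
$\Box_vu\geqslant0$. The homogeneity follows from (a).

Suppose that $\varphi=0$. As $H^0(\PP^1,\Str(m))=0$, there are unique holomorphic sections $t_i(x,q)$ of
$\Str(m)\otimes F_x$ over $D_i(x)$ with $s^q_{ij}(x)=t_i(x,q)-t_j(x,q)$. They are obtained by solving a
$\bar\partial$-equation on $\PP^1$, and so depend smoothly on $x$. Put $t_i(x):=t_i(x,1)$. By uniqueness,
$t_i(x,q)=t_i^q(x)$. Thus $t_i$ is a smooth section of weight $w$ on $U_i$, and $s_{ij}=t_i-t_j$.

Let us check that $t_i$ is holomorphic. Take a vector $z$ of type $(0,1)$ at $x$ and set
$z(q)=q_1z-q_2Jz$. For any complex vector $v$ we have $(qv)^{1,0}=q_1v^{1,0}+q_2(Jv)^{1,0}$, so $qz(q)$ has type
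$(0,1)$. By (b), the vector $\nabla_{z(q)}t_i^q\in F_x$ does not depend on $i$. It is a holomorphic function of
$q\in\C^2\setminus\{0\}$, homogeneous of degree $m+1<0$, and hence is zero. For $q=1$ we get $\nabla_zt_i=0$.

So the equivariant extension $0\to F\to F'\to\Str_U\to0$ defined by $e$ is split by a homogeneous analytic
section of $F'$. The direct image of $F'$ on $X$ is a graded reflexive coherent sheaf, and our section extends
to an analytic section of it. A homogeneous analytic section of a graded coherent sheaf on $X$ is algebraic,
as one sees by expanding it at the vertex. Therefore $e=0$.
\end{proof}

\subsection{A barrier function}
Since $\nabla^2(r^2/2)=g$, for a unit vector $v$ orthogonal to $\HH\xi$ we have
\begin{equation}\label{eq:logr}
dr|_{\HH v}=0,\qquad \Box_v\log r=4/r^2.
\end{equation}

\begin{Prop}\label{Prop:barrier}
Let $X$ be a terminal hyperk\"ahler cone. There are a smooth $\mathbb R_{>0}$-invariant function $\rho$ on $U$
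and a number $c_0$ with the following properties.
\begin{enumerate}
\item The sets $\{\rho\geqslant c,\ r=1\}$ are compact.
\item At every point with $\rho\leqslant c_0$ there is a unit vector $v\perp\HH\xi$ such that
$d\rho|_{\HH v}=0$ and $\Box_v\rho\geqslant0$.
\end{enumerate}
\end{Prop}
\begin{proof}
If $U=X\setminus\{0\}$, take $\rho=0$ and $c_0=-1$. Otherwise the singular locus has positive dimension, so
$n\geqslant3$. Let $Y\to X\setminus\{0\}$ be the functorial log resolution, and let $E=\sum E_i$ be the
preimage of the singular locus. The group $\C^\times$ acts on $Y$, and $Y/\C^\times$ is a compact orbifold.
All estimates below are made on the set $\{r=1\}$, whose closure in $Y$ is compact. The letter $c$ denotes
various positive constants.

\emph{Step 1.} We need two facts about $\omega$, viewed as a regular form on $Y$.

First, the restriction of $\omega$ to $E_i$ is generically pulled back from the image of $E_i$ in $X$, see
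\cite[Lemma 2.9]{Ka}. This image has dimension at most $2n-4$. Hence $\omega^{n-1}$ restricts to zero on each
$E_i$, which means that
\begin{equation}\label{eq:logvan}
\omega^{n-1}\in H^0\big(Y,\Omega_Y^{2n-2}(\log E)(-E)\big).
\end{equation}

Second, near every point of $Y$ there is a section $\eta$ of $\T_Y(-\log E)$ with $\omega(\xi,\eta)=1$. Indeed,
take a homogeneous $f\in\C[X]$ of positive weight that does not vanish at this point. Its Hamiltonian vector
field $H_f$ lifts to a logarithmic vector field on $Y$ by \cite[Corollary 4.7]{GKK}, and $\omega(\xi,H_f)$ is a
nonzero multiple of $f$.

\emph{Step 2.} There are $a_i>0$ such that $-\sum a_iE_i$ is relatively ample. Let $\sigma_i$ be the canonical
section of $\Str(E_i)$. The tautological bundle on $(X\setminus\{0\})/\C^\times$ is positive. So we can choose
invariant Hermitian metrics with $|\sigma_i|\leqslant1$, a smooth function $R>0$ on $Y$ with $R(ty)=|t|R(y)$,
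and $C>0$, so that the Levi form of $C\log R+\sum a_i\log|\sigma_i|^2$ extends to a K\"ahler metric on
$Y/\C^\times$. Set
$$\psi=C\log R+\sum_i a_i\log|\sigma_i|^2+\delta\sum_i|\sigma_i|^{1/n},\qquad \rho=\psi-C\log r,$$
where $\delta>0$ is small. The function $R/r$ is continuous and positive on $Y$, so (1) holds.

The Levi form of $|\sigma_i|^{1/n}$ is the sum of a bounded form and a positive multiple of
$|\sigma_i|^{1/n}\big|\partial\log|\sigma_i|^2\big|^2$. Put $|\sigma|=\prod|\sigma_i|$, and fix a Hermitian norm
$|\cdot|_{\log}$ on the quotient of $\T_Y(-\log E)$ by the Euler field. For small $\delta$ the Levi form of $\psi$
is then at least $c|\sigma|^{1/n}|\cdot|^2_{\log}$. Since $g$ is K\"ahler, $\Box_v\psi$ is, up to a positive
factor, the sum of the values of this Levi form on $v$ and on $Jv$. Hence
\begin{equation}\label{eq:Levi}
\Box_v\psi\geqslant c\,|\sigma|^{1/n}|v|_{\log}^2 .
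\end{equation}

\emph{Step 3.} At a given point choose unit vectors $v_1,\ldots,v_{n-2}$ whose quaternionic lines are orthogonal
to each other, to $\xi$, and to the gradient of $\rho$. These lines are $\omega$-orthogonal to $\xi$. Therefore
$$\big|\omega^{n-1}(\xi,\eta,v_1,Jv_1,\ldots,v_{n-2},Jv_{n-2})\big|$$
is a positive constant depending only on $n$. It does not change if multiples of the Euler field are added to
the last $2n-4$ arguments. The fields $\xi$ and $\eta$ are locally bounded sections of $\T_Y(-\log E)$. So
\eqref{eq:logvan} shows that one of the last $2n-4$ arguments, call it $v$, satisfies
$$|v|_{\log}\geqslant c\,|\sigma|^{-1/(2n-4)}.$$
By \eqref{eq:logr} and \eqref{eq:Levi},
$\Box_v\rho\geqslant c|\sigma|^{\frac1n-\frac1{n-2}}-4C$. This is positive once $|\sigma|$ is small, that is,
once $\rho$ is sufficiently negative.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:van}}
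By Proposition \ref{Prop:Penrose} it remains to show that $u=0$. Assume the contrary. The function $r^{-2m}u$ is
$\mathbb R_{>0}$-invariant, so it is bounded on each set $\{\rho\geqslant c\}$. Choose a smooth nondecreasing
function $\chi$ that is constant on $[c_0,\infty)$ and tends to $-\infty$ so fast that
$$f:=\log u-2m\log r+\chi(\rho)$$
tends to $-\infty$ together with $\rho$. Then $f$ attains its maximum at some point $x\in U$, and $u(x)>0$.

If $\rho(x)\leqslant c_0$, let $v$ be the vector from Proposition \ref{Prop:barrier}. Otherwise let $v$ be any unit
vector orthogonal to $\HH\xi$; it exists because $n\geqslant2$. In both cases the differential of $\chi(\rho)$
vanishes on $\HH v$, and $\Box_v\chi(\rho)\geqslant0$. Since $df=0$ at $x$, we also get $du|_{\HH v}=0$. Hence
$\Box_v\log u=u^{-1}\Box_vu\geqslant0$. Now \eqref{eq:logr} gives $\Box_vf\geqslant-8m/r^2>0$, which is impossible
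at a maximum. \qed

\section{Chiralizations}\label{S:chiral}
From now on $X$ is a terminal hyperk\"ahler cone. We consider sheaves on the $\C^\times$-stable Zariski open
subsets of $U$. The affine sets $X_f\subset U$ with $f$ homogeneous form a base, and we call them \emph{basic}.

\subsection{Definitions}
Let $\J=\bigoplus_{p\geqslant0}\J_p$ be the sheaf of functions on the arc space of $U$. It is the universal
commutative algebra with a derivation $\partial$ that receives a homomorphism from $\J_0=\Str_U$. The grading by
$p$, in which $\partial$ has degree $1$, is called \emph{order}. The grading by \emph{weight} comes from the action
of $\C^\times$ on $U$ and is preserved by $\partial$. The sheaf $\J$ is a vertex Poisson algebra \cite{A1}. We
write its brackets as $a_{[l]}b$, $l\geqslant0$. They are determined by $f_{[0]}f'=\{f,f'\}$ and $f_{[l]}f'=0$ for
$l>0$, where $f,f'\in\Str_U$.

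Each $\J_p$ is a vector bundle. It has an equivariant filtration with subquotients
$\bigotimes_{j\geqslant1}S^{a_j}\Omega$, where $\sum ja_j=p$. These are summands of $\Omega^{\otimes a}$ with
$a\geqslant\min(p,1)$. So Theorem \ref{Thm:van} gives the following.

\begin{Cor}\label{Cor:van}
For $i=0,1$ we have $H^i(U,\T^{\otimes b}\otimes\J_p)_w=0$ whenever $w+b+i<\min(p,1)$.
\end{Cor}

A \emph{truncated algebra} of length $k$ is a flat vertex algebra $A$ over $\C[h]/(h^k)$, graded by order and by
weight, with the following properties:
\begin{itemize}
\item $h$ has order $-1$ and weight $2$;
\item if $a,b$ have orders $p,p'$ and weights $w,w'$, then $a_{(l)}b$ has order $p+p'-l-1$ and weight $w+w'$;
\item $A/hA$ is commutative and has no elements of negative order.
\end{itemize}

\begin{defi}
A \emph{chiralization} $\V$ of $U$ is a sequence of sheaves of vertex algebras $\V_k$, $k\geqslant1$, whose sections
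over basic sets are truncated algebras of length $k$, together with identifications $\V_{k+1}/h^k=\V_k$ and
$\V_1=\J$. For $l\geqslant0$ one then defines operations $a_{[l]}b:=h^{-1}a_{(l)}b$ on $\V_k$, by lifting $a,b$ to
$\V_{k+1}$. We require that on $\V_1$ these are the brackets of $\J$.
\end{defi}

Isomorphisms of chiralizations are assumed to be $\C[h]$-linear, bigraded, and equal to the identity on $\J$.
This notion is a graded version of the one in \cite{AKM}.

\subsection{Uniqueness}
\begin{Thm}\label{Thm:unique}
Let $X$ be a terminal hyperk\"ahler cone. Between any two chiralizations $\V,\V'$ of $U$ there is exactly one
isomorphism.
\end{Thm}
\begin{proof}
Suppose that $\phi:\V_k\to\V'_k$ is an isomorphism that also preserves the operations $a_{[l]}b$. For $k=1$ we
take the identity. We will show that $\phi$ lifts uniquely to an isomorphism $\V_{k+1}\to\V'_{k+1}$, and that the
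lift again preserves these operations.

\emph{Step 1.} Let $P\subset\V_{k+1}\times\V'_{k+1}$ consist of the pairs $(a,a')$ such that $\phi(a)=a'$ modulo
$h^k$. Let $N=0\times h^k\V'_{k+1}\cong h^k\J$ be the kernel of the projection $P\to\V_{k+1}$. By the assumption on
$\phi$, the sheaf $P$ is closed under the operations $a_{[l]}b$. So $\mathcal E:=P/hP$ is a commutative vertex
algebra, that is, a commutative algebra with a derivation. Flatness gives $N\cap hP=0$, and $N+hP$ is the kernel of
$P\to\J$. We get a square-zero extension
$$0\to N\to\mathcal E\to\J\to0.$$

The graph of a lift of $\phi$ is the same thing as a bigraded vertex $\C[h]$-subalgebra of $P$ complementary to $N$.
Such a subalgebra contains $hP$, because $hN=0$. Hence lifts of $\phi$ correspond to bigraded splittings
$\J\to\mathcal E$ compatible with products and with $\partial$. By the universal property of $\J$, these correspond
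to graded algebra splittings of the order zero part
$$0\to h^k\J_k\to\mathcal E_0\to\Str_U\to0.$$
Since $U$ is smooth, such splittings exist over basic sets. They form a torsor under the sections of
$\T\otimes\J_k$ of weight $-2k$. By Corollary \ref{Cor:van}, $H^i(U,\T\otimes\J_k)_{-2k}=0$ for $i=0,1$. So there
is a unique lift, which we again denote by $\phi$.

\emph{Step 2.} Define maps $\beta_l:\J\times\J\to\J$, $l\geqslant0$, by
$$h^k\beta_l(a,b)=\phi(a_{[l]}b)-\phi(a)_{[l]}\phi(b).$$
They satisfy the same sesquilinearity and skew-symmetry relations as the brackets. They are also derivations in
$b$. To see this, use the identity
$$a_{[l]}(b_{(-1)}c)=b_{(-1)}(a_{[l]}c)+\sum_{j=0}^l\binom lj(a_{[j]}b)_{(l-1-j)}c,$$
and note that the terms with $j<l$ do not contribute to $\beta_l$, because nonnegative products with multiples of
$h^k$ vanish in $\V'_{k+1}$. It is therefore enough to prove that all $\beta_l$ vanish on $\Str_U\times\Str_U$.

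There $\beta_l$ takes values in $\J_{k-l}$ and has weight $-2k-2$. Suppose that $l$ is the largest index for which
this restriction is nonzero. By skew-symmetry it is a derivation in both arguments. So it is a nonzero element of
$H^0(U,\T^{\otimes2}\otimes\J_{k-l})_{-2k-2}$, contrary to Corollary \ref{Cor:van}.
\end{proof}

\subsection{Global sections}\label{SS:global}
Assume that $U$ has a chiralization $\V$. Let $\Gamma(\V)$ be the direct sum over all bidegrees $(p,w)$ of the
spaces $\varprojlim_k\Gamma(U,\V_k)_{p,w}$. It is torsion free over $\C[h]$, and $\Gamma(\V)/h$ embeds into
$\Gamma(U,\J)$. Define the \emph{conformal weight} by $\Delta=p+w/2$, so that $h$ has conformal weight $0$.

The $\C[X]$-modules $\Gamma(U,\J_p)$ are finitely generated. By Corollary \ref{Cor:van} their weights are
nonnegative, and are positive when $p>0$. It follows that each $\Gamma(\V)_\Delta$ is a graded free $\C[h]$-module
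of finite rank, which is zero for $\Delta<0$. Thus
$$\VV(X):=\Gamma(\V)/(h-1)$$
is a $\frac12\Z_{\geqslant0}$-graded vertex algebra with finite dimensional components. By Theorem \ref{Thm:unique}
it does not depend on $\V$, and every graded Poisson isomorphism $X\cong X'$ induces an isomorphism
$\VV(X)\cong\VV(X')$.

A nonzero $u\in\VV(X)_\Delta$ is the image of a unique bihomogeneous element of $\Gamma(\V)$ that is not divisible
by $h$. The class of this element in $\Gamma(U,\J_p)$ is called the \emph{symbol} of $u$, and $p$ is called the
\emph{order} of $u$. By the bounds above, an element of positive order $p$ has conformal weight at least
$p+\frac12$.

\subsection{Localization}
We now attach a chiralization to each chiral quantization of $X$. The construction follows \cite{AKM}. We include
the proofs because the associated graded algebras of our VOAs need not be algebras of functions on arcs.

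\begin{Lem}\label{Lem:loc}
Let $A$ be a truncated algebra of length $k$, let $f\in A$ be bihomogeneous of order $0$, and put $t=f_{(-1)}$.
Then $A_f:=\C[t^{\pm1}]\otimes_{\C[t]}A$ is a truncated algebra with $A_f/h=(A/h)_f$. The map $A\to A_f$ is
universal among homomorphisms to truncated algebras in which $f$ is invertible modulo $h$.
\end{Lem}
\begin{proof}
Recall that a linear map of $\C[t]$-modules is a differential operator if it is killed by a power of $[t,\cdot]$.
Such a map extends uniquely to a differential operator between the localizations. The same holds for multilinear
maps that are differential operators of bounded order in each argument.

We have $[t,a_{(l)}]=\sum_{j\geqslant0}(-1)^j(f_{(j)}a)_{(l-1-j)}$ and $f_{(j)}a\in hA$. So $a_{(l)}$ is killed by
$[t,\cdot]^k$. Since $[\partial,t]=(\partial f)_{(-1)}$, the map $\partial$ is a differential operator too. Next,
$a_{(l)}b=\sum_{j\geqslant0}\pm\frac1{j!}\partial^j(b_{(l+j)}a)$. If the orders of $a,b$ are fixed, the number of
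terms here is bounded, because all orders in $A$ exceed $-k$. So on components of fixed orders the products are
differential operators in both arguments, and they extend to $A_f$.

On such components each axiom of a vertex algebra asserts the vanishing of a polydifferential operator. Hence the
axioms hold in $A_f$, and $f_{(-1)}$ acts there as $t$. Flatness and the description of $A_f/h$ follow from the
exactness of localization. Finally, let $A\to B$ be a homomorphism with $f$ invertible in $B/h$. Then $t$ is
bijective on $B$. The $\C[t]$-linear extension $A_f\to B$ preserves the products, by the uniqueness of extensions of
differential operators.
\end{proof}

\begin{Prop}\label{Prop:loc}
Let $V$ be a chiral quantization of $X$. Then $U$ has a chiralization, and there is a canonical graded homomorphism
$\iota:V\to\VV(X)$ with the following properties.
\begin{enumerate}
\item If a homogeneous $a\in V$ has nonzero image in $\C[X]$, then this image is the symbol of $\iota(a)$.
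\item If $T$ is the conformal vector of $V$, then $\iota(T)_{(0)}=\partial$, and $\iota(T)_{(1)}$ is the grading
operator of $\VV(X)$.
\end{enumerate}
\end{Prop}
\begin{proof}
Let $F^pV$ be Li's decreasing filtration \cite{Li2}, with $F^pV=V$ for $p\leqslant0$. Then $\gr V$ is a vertex
Poisson algebra, generated as a differential algebra by $\gr^0V=R_V$. Equip
$V_h=\bigoplus_{p\in\Z}h^{-p}F^pV$ with the products $h^{l+1}a_{(l)}b$. Give $h^{-p}F^pV_\Delta$ order $p$ and
weight $2(\Delta-p)$. Then $V_h/h=\gr V$, $V_h/(h-1)=V$, and the algebras $V_h/h^k$ are truncated. By Lemma
\ref{Lem:loc} they define presheaves $\V_k$ on the basic sets. These are sheaves, because they are finitely filtered
by copies of the quasi-coherent sheaf $\V_1$.

Let us show that $\V_1=\J$. The nilradical of $R_V$ is a Poisson ideal, so its support is a Poisson subvariety of
$X$. This subvariety is proper, and hence does not meet $U$. Thus $\V_1$ is the quotient of $\J$ by a graded vertex
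Poisson ideal with no elements of order $0$. Suppose that $a$ is a nonzero local section of this ideal of minimal
order. Write $a$ as a polynomial in the derivatives of local coordinates $x_i$, and let $l\geqslant1$ be the largest
number such that some $\partial^lx_j$ occurs. By minimality,
$$0=(x_i)_{[l]}a=l!\sum_j\{x_i,x_j\}\frac{\partial a}{\partial(\partial^lx_j)}$$
for all $i$. This contradicts the nondegeneracy of the bracket.

So $\V$ is a chiralization. The map $V_h\to\Gamma(\V)$ gives $\iota$ at $h=1$, and (1) is clear. In $V_h$ we have
$T_{(0)}=h^2\partial$ and $T_{(1)}=h^2\Delta$, where $\Delta$ stands for the grading operator. These are equalities
of differential operators, so they persist after localization. This proves (2).
\end{proof}

\section{Vertex operator algebras}\label{S:VOA}
\subsection{Main theorem}
Let $V$ be a chiral quantization of $X$. We say that a $V$-module $L$ has \emph{full support} if the annihilator of
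$L/V_{(-2)}L$ in $R_V$ is nilpotent.

\begin{Thm}\label{Thm:main}
Let $X$ be a terminal hyperk\"ahler cone and $V$ a chiral quantization of $X$.
\begin{enumerate}
\item The image of the conformal vector under $\iota:V\to\VV(X)$ does not depend on $V$.
\item The map $\iota$ is surjective in conformal weights $\leqslant1$, and $\VV(X)$ is an ordinary $V$-module of
finite length.
\item If $V$ is simple and self-dual, then $\iota$ is injective and $\VV(X)=V\oplus N$ as $V$-modules. Every simple
submodule of $N$ has full support and lowest weight in $\{\frac32,2,\frac52,\ldots\}$. In particular, if $V$ has no
simple ordinary module with these two properties, then $V\cong\VV(X)$.
\end{enumerate}
\end{Thm}

\begin{Cor}\label{Cor:main}
Let $V,V'$ be simple chiral quantizations of a terminal hyperk\"ahler cone. Then they have the same central charge,
their weight one Lie algebras are isomorphic with the same levels, and they have a common conformal extension of
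finite length. If both are self-dual and satisfy the last condition of Theorem \ref{Thm:main}(3), then there is an
isomorphism of VOAs $V\cong V'$ inducing the identity on $\C[X]$.
\end{Cor}

\subsection{Proof of the main theorem}
(1) Let $u\in\VV(X)_2$ be the difference of the images of the conformal vectors of two chiral quantizations. By
Proposition \ref{Prop:loc}, $u_{(0)}=u_{(1)}=0$, and all homogeneous functions on $X$ are symbols. If $u\neq0$, its
symbol $\alpha$ therefore satisfies $\alpha_{[0]}f=\alpha_{[1]}f=0$ for all $f\in\C[X]$. The order of $u$ is $0$ or
$1$. In the first case $\alpha$ is a Poisson central function of weight $4$, so $\alpha=0$. In the second case
$\alpha$ is a $1$-form, and $\alpha_{[1]}f$ is, up to sign, its value on $H_f$. Again $\alpha=0$. Hence $u=0$.

(2) All nonzero elements of conformal weight $\leqslant1$ have order $0$, so they are determined by their symbols in
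$\C[X]$. The surjectivity follows from Proposition \ref{Prop:loc}(1). By part (2) of that proposition, $\VV(X)$ is
an ordinary module.

The variety $X$ has finitely many symplectic leaves \cite{Ka}. So $V$ has finitely many simple ordinary modules, by
\cite[Theorem 4.1]{AK}. (The argument there also covers half-integral weights. The associated graded of the Zhu
algebra is a Poisson quotient of the part of $R_V$ of even weight. So its spectrum has finitely many leaves, and
\cite{ES} applies.) Choose $\Delta_0$ larger than the real parts of the lowest weights of these modules. Every
nonzero subquotient of $\VV(X)$ has a simple subquotient, and so is nonzero in some conformal weight
$\leqslant\Delta_0$. Hence the length of $\VV(X)$ is at most $\sum_{\Delta\leqslant\Delta_0}\dim\VV(X)_\Delta$.

(3) Since $V$ is simple, we can identify it with $\iota(V)$. Let $\epsilon$ be the projection of $\VV(X)$ to
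$\VV(X)_0=\C$, viewed as a vector in the contragredient $V$-module. By (2), $L_1\VV(X)_1=L_1V_1=0$. This means that
$L_{-1}\epsilon=0$. By \cite{Li1}, the map $a\mapsto a_{(-1)}\epsilon$ is then a homomorphism of $V$-modules. Let
$N\subset\VV(X)$ be the annihilator of its image. This is a submodule, and
$\dim(\VV(X)/N)_\Delta\leqslant\dim V_\Delta$ for all $\Delta$. On the other hand, $N\cap V$ is an ideal of $V$ not
containing $1$, so it is zero. Therefore $\VV(X)=V\oplus N$, and $N$ lives in conformal weights $\geqslant\frac32$.

Let $L\subset N$ be a simple submodule. It exists if $N\neq0$, by (2). Pick a homogeneous $u\in L$ of minimal order
$p$. All nonzero homogeneous elements of $V_{(-2)}L$ have order greater than $p$. If $a\in V$ is homogeneous with
nonzero image in $\C[X]$, then $a_{(-1)}u$ has order exactly $p$, because $\J_p$ is torsion free. So $a$ does not
annihilate $L/V_{(-2)}L$, and $L$ has full support. \qed

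\subsection{Examples}
We write $L_k(\g)$ for the simple affine VOA of level $k$, and $\mathbb O$ for the minimal nilpotent orbit in $\g$.
Suppose that the associated variety of $L_k(\g)$ is $\overline{\mathbb O}$ and that its minimal Drinfeld--Sokolov
reduction is $\C$. By \cite{A2}, the Slodowy slice then meets the associated scheme in a reduced point. So $L_k(\g)$
is a chiral quantization of $\overline{\mathbb O}$.

\begin{Ex}
Let $\g$ be of type $D_4,E_6,E_7$ or $E_8$, and $k=-h^\vee/6-1$. By \cite{AM}, the VOA $L_k(\g)$ satisfies the
conditions above and is its own only simple ordinary module. So $\VV(\overline{\mathbb O})=L_k(\g)$. This algebra is
generated in conformal weight $1$. By Theorem \ref{Thm:main}(2), every chiral quantization of $\overline{\mathbb O}$
surjects onto it, and it is the only simple one.
\end{Ex}

\begin{Ex}
Let $M$ be a symplectic vector space of dimension at least $4$ and $\Gamma\subset\operatorname{Sp}(M)$ a finite
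group without symplectic reflections. The $\Gamma$-invariants in the localization of the $\beta\gamma$-system
$\beta\gamma(M)$ form a chiralization for $X=M/\Gamma$. By the Hartogs theorem, $\VV(X)=\beta\gamma(M)^\Gamma$. So
every simple chiral quantization of $M/\Gamma$ is a conformal subalgebra of $\beta\gamma(M)^\Gamma$, and has central
charge $-\frac12\dim M$.
\end{Ex}

\begin{Ex}
Terminality cannot be dropped. The VOAs $L_{-1/2}(\mathfrak{sl}_2)$ and $L_{-4/3}(\mathfrak{sl}_2)$ both reduce to
the trivial Virasoro minimal model, and so both are chiral quantizations of $\C^2/\pm1$. Their central charges are
$-1$ and $-6$.
\end{Ex}

\section{Hamiltonian reduction}\label{S:red}
\subsection{Definitions}
Let a connected semisimple group $G$ act linearly on a symplectic vector space $M$, with quadratic moment map $\mu$.
Put $Z=\mu^{-1}(0)$ and $X=Z\quo G$. Assume that $\tr_M(xy)=2\tr_\g(\operatorname{ad}x\operatorname{ad}y)$ for all
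$x,y\in\g$. Then the BRST differential $d=Q_{(0)}$ on the tensor product of $\beta\gamma(M)$ with the $bc$-system of
$\g$ has square zero. The \emph{relative complex} $C$ consists of the $G$-invariants in the subalgebra generated by
$\beta\gamma(M)$, $b$ and $\partial c$. Set $V(G,M):=H^0(C,d)$. This is the ghost number zero part of the chiral
algebra of the gauge theory $(G,M)$, see \cite{B+}.

We impose two conditions.
\begin{itemize}
\item[(i)] $X$ is a terminal symplectic singularity, and the preimage $Z^\circ\subset Z$ of $U$ is a principal
$G$-bundle over $U$.
\item[(ii)] For every $p\geqslant0$ the scheme $Z_p$ of $p$-jets in $Z$ has dimension $(p+1)(\dim M-\dim G)$, and
the jets based outside $Z^\circ$ have codimension at least $2$ in $Z_p$.
\end{itemize}
Under (i), the hyperk\"ahler quotient of the flat metric on $M$ makes $X$ a hyperk\"ahler cone.

\subsection{Main result}
\begin{Thm}\label{Thm:BRST}
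Assume (i) and (ii). Then $U$ has a chiralization and $V(G,M)\cong\VV(X)$. So, for two pairs $(G,M)$ and $(G',M')$
satisfying these conditions, every graded Poisson isomorphism $X\cong X'$ lifts to an isomorphism
$V(G,M)\cong V(G',M')$. Moreover, every simple chiral quantization of $X$ embeds into $V(G,M)$.
\end{Thm}

The comparison of a reduction with the sections of a reduced sheaf is modelled on \cite[Subsection 4.2]{L1}. For
vertex algebras, comparison maps of this kind appear in \cite{AKM,CSYZ}.

\begin{proof}
Let $C_h$ be the version of $C$ over $\C[h]$ in which the operator products of the free fields are multiplied by
$h$, and $d=h^{-1}Q_{(0)}$. Give the generators from $M^*$, $b$ and $c$ order $0$, and weights $1$, $2$ and $0$,
respectively. Then $d$ preserves both gradings. Lemma \ref{Lem:loc} holds for superalgebras and even $f$, with the
same proof. The differential extends to the localizations, because $[d,f_{(-1)}]=(df)_{(-1)}$. So $C_h/h^k$ defines
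a sheaf of complexes $\mathcal C_k$ on $M\quo G$.

The complex $C_h/h$ is the relative Lie algebra cochain complex of $(\g[t],\g)$ with values in the Koszul complex of
the functions $\partial^j\mu$. By (ii), the Koszul complex is a resolution of the algebra of functions on arcs in
$Z$. Over a basic set, the arcs in $Z^\circ$ form a principal $G[[t]]$-bundle over the arcs in $U$. So the
cohomology of $\mathcal C_1$ is supported on $X$, and over $U$ it is $\J$, placed in degree $0$. By the long exact
sequences, the complexes $\mathcal C_k$ also have cohomology only in degree $0$ over $U$, and these cohomology
sheaves $\V_k$ form a chiralization.

Let $S=X\setminus U$. By (ii), $Z_p$ is a complete intersection. Hence the local cohomology of $\C[Z_p]$ with support
in the preimage of $S$ vanishes in degrees $\leqslant1$. Filter the order $p$ part of $C_h/h$ by the number $j$ of
ghosts $\partial^ic$. The $j$-th piece is quasi-isomorphic to a direct summand of a sum of copies of $\C[Z_p]$, placed
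in degree $j\geqslant0$. So the hypercohomology of $\mathcal C_1$ with support in $S$ vanishes in degrees
$\leqslant1$. The same follows for all $\mathcal C_k$, and therefore
$$H^0(C_h/h^k)\xrightarrow{\sim}\Gamma(U,\V_k).$$
In a given bidegree $C_h=C_h/h^k$ for large $k$. Thus $H^0(C_h)=\Gamma(\V)$. The element $h-1$ is not a zero divisor
on the graded modules $H^i(C_h)$, so setting $h=1$ gives $V(G,M)=\VV(X)$. The remaining claims follow from Subsection
\ref{SS:global} and Proposition \ref{Prop:loc}.
\end{proof}

\begin{Ex}
Let us check (i) and (ii) for superconformal QCD, where $G=\operatorname{SL}_N$ with $N\geqslant2$, and
$M=T^*\Hom(\C^{2N},\C^N)$. Write points of $M$ as pairs $(x,y)$, and put $B=\C[t]/(t^{p+1})$.

For a fixed $p$-jet $x$ the equations of $Z_p$ are linear in $y$. The relations between them are the elements
$a\in\mathfrak{sl}_N(B)$ with $ax=0$. A nonzero such $a$ exists exactly when $x(0)$ is not surjective. Suppose that
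the image of $a$ has dimension $\ell>0$ over $\C$. Then $ax=0$ imposes $2N\ell$ conditions on $x$. By the Smith normal
form, such $a$ depend on at most $(2N-1)\ell-1$ parameters. So the jets with $x(0)$ not surjective form a set whose
dimension is smaller than the expected dimension of $Z_p$ by at least $2$. Points with surjective $x$ have closed
free orbits, so they lie in $Z^\circ$. This proves (ii), and shows that $Z$ and $X$ are normal.

Closed orbits with nontrivial stabilizer correspond to square-zero matrices $yx$ of rank at most $N-2$. They form a
Poisson subvariety of dimension $2(N^2-4)$, while $\dim X=2(N^2+1)$. Hence this subvariety is $X\setminus U$, and it
has codimension $10$. By Flenner's extension theorem \cite{F}, $X$ is a symplectic singularity. So (i) holds.
\end{Ex}

\end{document}
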